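\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cp{\C P}
\newcommand\rp{\R P}
\newcommand\GL{{\rm GL}}
\newcommand\moduli{\mathcal{M}}
\newcommand\A{\mathcal{A}}
\newcommand\U{\mathcal{U}}
\newcommand\e{\varepsilon}
\newcommand\w{\omega}
\DeclareMathOperator{\conj}{conj}

\begin{document}

\title[Exotic real cubic hypersurfaces]{Exotic components of the moduli space of real cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth real cubic hypersurface of dimension at most four is determined
up to deformation by the topology of complex conjugation. We show that
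this fails in every sufficiently large dimension $n$, even when the
real locus is an unknotted $\rp^n$. The moduli space has at least
$2^{cn^4}$ components whose members can be carried onto the Fermat cubic
by Hamiltonian isotopies of $\cp^{n+1}$ commuting with complex
conjugation. Up to the value of $c$, this is the total number of
components. The cubics are given by explicit equations.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec-intro}

The subject of this paper is the question whether the topology of a real
cubic hypersurface determines its deformation class. For cubic surfaces
the answer is yes, by the work of Schl\"afli \cite{schlafli} and Klein
\cite{klein}: there are five classes, told apart by their real loci.
Allcock, Carlson and Toledo \cite{ACT} gave this a geometric form. They
matched the five classes with the five conjugacy classes, up to sign, of
anti-involutions of the cohomology lattice of the cyclic triple cover of
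$\cp^3$, and identified each component of the moduli space with an open
subset of an arithmetic quotient of real hyperbolic $4$-space. They also
pointed out that no classification of real cubics was available beyond
dimension four. We show that in high dimensions there can be no
classification by topological invariants, nor by symplectic ones.

To state the results we need some terminology. Let $\moduli_0^\R(n)$ be
the quotient by $\GL(n+2,\R)$ of the space of real cubic forms that define
a smooth hypersurface in $\cp^{n+1}$. Its connected components are the
{\it deformation classes} of real cubic $n$-folds. We give $\cp^{n+1}$ its
Fubini--Study form and write $\conj$ for complex conjugation. We call a
smooth real cubic {\it symplectically standard} if some Hamiltonian isotopy
of $\cp^{n+1}$, commuting at all times with $\conj$, carries it onto the
Fermat cubic
$$
w_0^3+\dots+w_{n+1}^3=0.
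$$
Such a cubic is equivariantly symplectomorphic to the Fermat cubic, and its
real locus is isotopic to a hyperplane in $\rp^{n+1}$.

\begin{theorem}
\label{thm-main}
There are constants $c,C>0$ such that the following holds for all
sufficiently large $n$. At least $2^{cn^4}$ components of
$\moduli_0^\R(n)$ consist of symplectically standard cubics, while
$\moduli_0^\R(n)$ has at most $2^{Cn^4}$ components altogether.
\end{theorem}

The upper bound is a standard consequence of Milnor's estimate
\cite{milnor}. We include it to show that the lower bound has the right
order. Our second result says that passing to the cyclic cover, as in
\cite{ACT}, does not help.

\begin{corollary}
\label{cor-covers}
For the cubics $F$ in these $2^{cn^4}$ components, the triple covers
$y^3=F$ of $\cp^{n+1}$ are all diffeomorphic, by diffeomorphisms commuting
with complex conjugation and with the deck group. In particular their
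cohomology lattices over $\Z[e^{2\pi i/3}]$, equipped with their
anti-involutions, are all isomorphic.
\end{corollary}

A family of complex varieties is called quasi-simple if its real members
are determined up to deformation by their equivariant diffeomorphism
types; see \cite{DIK} for the history of this notion. Cubic curves and
surfaces are quasi-simple, and more generally so are rational surfaces
\cite{DK}. Krasnov \cite{krasnov} found nine classes of real cubic
threefolds, distinguished by the homology of the real locus and its class
in the complex locus. Finashin and Kharlamov \cite{FK} found $75$ classes of
real cubic fourfolds, distinguished by the action of conjugation on middle
homology. So cubics are quasi-simple in all the dimensions in which they
have been classified.

The closest negative results that we know concern varieties of general type
or of high degree. Marin \cite{marin} used B\'ezout's theorem to separate
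isotopic plane curves of degree seven. Kharlamov and Kulikov \cite{KK}
showed that Campedelli surfaces are not quasi-simple. Nabutovsky
\cite{nabutovsky} deduced from undecidability theorems that in high
dimensions there are algebraic spheres which are isotopic to the round
sphere, but not through nonsingular hypersurfaces of the same degree. His
conclusion resembles ours, but his degrees are unbounded and his isotopies
concern only the real locus. For the growth of the number of classes of
plane curves with the degree, see \cite{OK}.

Our method is to build a cubic that has no room to move. We take a
hyperplane section $\ell=0$ of a cubic $P$ close to a diagonal one, as in
Sylvester's pentahedral form of a cubic surface. The section is singular
just when $0$ is a critical value of $3\ell-P$. This function has $2^{n+3}$
critical points, all real, and many of its critical values lie
exponentially close to $0$ on either side. We prove that a deformation in
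which none of them crosses $0$ is trivial up to an exponentially small
error. The idea behind this is familiar from threshold logic, where the
signs of a linear function on the vertices of a cube can determine the
function to exponential precision; see \cite{hastad}.

On the other hand, we arrange for the critical points to come in close
pairs, with both members of a pair on the same side of $0$. These pairs can
be cancelled by a perturbation that is only nearly holomorphic, and this
gives the isotopy. They cannot be cancelled algebraically. The width of
each pair is governed by a value of a quadratic form, and that form is
already determined by its values at the other critical points.

Section~\ref{sec-family} defines the cubics, and
section~\ref{sec-isotopy} shows that they are symplectically standard.
Section~\ref{sec-model} contains the combinatorial heart of the argument,
which we use in section~\ref{sec-class} to confine their deformation
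classes. We count the classes in section~\ref{sec-count}. The dimensions
for which the proof works are very large, and it says nothing about cubic
fivefolds.

\section{A family of real cubics}
\label{sec-family}

\subsection{Notation}
Throughout the paper $n$ is large, and
$$
k=\lfloor n/200\rfloor,\qquad \delta=2^{-k},\qquad \eta=\delta^{0.3}.
$$
The norm $\|\cdot\|$ of a polynomial is the sum of the absolute values of
its coefficients. We write $O(b)$ for a number or polynomial whose absolute
value or norm is at most $n^Nb$, where $N$ is an absolute constant. Since
$\delta$ is exponentially small in $n$, a quantity $O(\delta^a)$ is smaller
than any fixed multiple of $\delta^{a'}$ when $a>a'$ are fixed. We use this
without comment. A polynomial is {\it multilinear} if it has degree at most
one in each variable.

\subsection{The variables}
We use $n-5$ variables $x_i$, each with a weight $c_i$, as follows.
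\begin{enumerate}
\item There are four {\it selectors} $x_1,\dots,x_4$, of weight $1$.
\item There is one variable of weight $1+\delta$.
\item There are four {\it registers}. Each consists of a pool of $20k$
variables of weight $1$ and, for each $j=1,\dots,k$, a pool of $18$
variables of weight $1+2^{-j}$.
\item The other $n-152k-10\geq n/5$ variables have weight $1$ and are called
{\it free}.
\end{enumerate}
We set $\ell=\sum c_ix_i$. Since every pool has even size, $\ell(\sigma)$ is
an odd multiple of $\delta$ for every vector $\sigma$ with entries $\pm1$.

Let $\Theta$ be the set of the eight vectors $\theta\in\{\pm1\}^4$ with
$\theta_4=1$. For each of them we introduce another variable $z_\theta$ and
the linear form
$$
L_\theta=\theta_1x_1+\theta_2x_2+\theta_3x_3-3x_4 .
$$
For a sign vector $\sigma$ we have $L_\theta(\sigma)=0$ if
$(\sigma_1,\dots,\sigma_4)=\pm\theta$, and $|L_\theta(\sigma)|\in\{2,4,6\}$
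otherwise. So exactly one $L_\theta$ vanishes at $\sigma$. We call this
$\theta$ the {\it idle} index of $\sigma$.

The variables $x_i$ and $z_\theta$ are coordinates on $\R^{n+3}$. We write
$H\cong\R^{n+2}$ for the hyperplane $\ell=0$, and $H_\C$ for its
complexification.

\subsection{The cubics}
By Dirichlet's theorem on simultaneous approximation, there is an integer
$j$ with $1\leq j\leq10^6$ such that $\kappa=j\delta^{0.6}$ has the following
property. For each $m\in\{2,4,6\}$ there is $\nu(m)\in2\delta\Z$ with
\begin{equation}
\label{eq-dirichlet}
\bigl|\kappa(m^2+\eta)^{3/2}-\nu(m)\bigr|\leq\delta/50 .
\end{equation}
We fix such a $\kappa$ and set $\nu(-m)=-\nu(m)$ and $\nu(0)=0$.

Put $\delta'=2^{-\lfloor0.9k\rfloor}$. Let $\A$ be the set of multilinear
cubic forms in the free variables whose coefficients lie in $\delta'\Z$ and
have absolute value at most $\delta^{0.6}$. There are at least
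$\delta^{-0.3}/2$ choices for each coefficient, so
\begin{equation}
\label{eq-size-of-A}
|\A|\geq2^{c_0n^4}
\end{equation}
for an absolute constant $c_0>0$. For $A\in\A$ we define
\begin{equation}
\label{eq-P}
P_A=\sum_i c_ix_i^3+A+\kappa\sum_{\theta\in\Theta}
\Bigl(z_\theta^3-3z_\theta\bigl(L_\theta^2+\eta x_1^2\bigr)\Bigr),
\qquad F_A=P_A|_H .
\end{equation}
The $F_A$ are our examples. Until section~\ref{sec-count} we fix $A$ and
write $P$ for $P_A$. All estimates are uniform in $A$.

For sign vectors $\sigma=(\sigma_i)$ and $\tau=(\tau_\theta)$, the
{\it model point} $\w=\w(\sigma,\tau)$ is the point with $x=\sigma$ and
$z_\theta=\tau_\theta|L_\theta(\sigma)|$. Its {\it height} is
$$
h(\w)=\ell(\sigma)-\tfrac12A(\sigma)+\sum_\theta\nu(z_\theta).
$$
The function $h-\ell$ on model points takes values in $2\delta\Z$, is
$O(\delta^{0.6})$, and does not depend on the register variables. In
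particular, $h(\w)$ is an odd multiple of $\delta$.

\subsection{Singular points and critical points}
Critical points are always taken in $\C^{n+3}$.

\begin{lemma}
\label{lem-lagrange}
Let $Q$ be a cubic form on $\C^{n+3}$ whose only critical point is $0$. The
singular points of the cubic $Q|_{H_\C}$ are the lines spanned by those
critical points of $3\ell-Q$ whose critical value is $0$. Nondegenerate
critical points give nodes.
\end{lemma}

\begin{proof}
A nonzero point $p\in H_\C$ is singular just when $dQ(p)=3t\ell$ for some $t$.
By hypothesis $t\neq0$, and after scaling $p$ we have $t=1$. At a critical
point $p$ of $3\ell-Q$, Euler's formula gives $Q(p)=\ell(p)$. So the critical
value is $2\ell(p)$, which vanishes just when $p\in H_\C$. Finally, the
restriction of a nondegenerate Hessian to a hyperplane has corank at most
one.
\end{proof}

\begin{lemma}
\label{lem-location}
Let
$$
Q=\sum c_ix_i^3+A+\kappa\sum(z_\theta^3-3z_\theta\mu_\theta)+G,
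$$
where the $\mu_\theta$ are quadratic forms in $x$ of norm at most $n^2$ and
$G$ is a cubic form of norm at most $\delta^{0.94}$. Then $0$ is the only
critical point of $Q$. Every critical point of $3\ell-Q$ satisfies
$$
x_i=\sigma_i+O(\delta^{0.6}),\qquad
z_\theta^2=\mu_\theta(x)+O(\delta^{0.34})
$$
for some sign vector $\sigma$. If $G=0$ then $z_\theta^2=\mu_\theta(x)$, and
the critical value is
\begin{equation}
\label{eq-critical-value}
2\ell(\sigma)-A(\sigma)+2\kappa\sum z_\theta^3+O(\delta^{1.2}).
\end{equation}
\end{lemma}

\begin{proof}
For $t=0$ or $1$, the equation $dQ(p)=3t\ell$ reads
\begin{equation}
\label{eq-critical}
x_i^2=t+E_i(p),\qquad z_\theta^2=\mu_\theta(x)+E_\theta(p).
\end{equation}
Here $E_i=O(\delta^{0.6})$ and $E_\theta=O(\|G\|/\kappa)=O(\delta^{0.34})$
are quadratic forms. Hence $|p|^2=O(t+\delta^{0.34}|p|^2)$, and so
$|p|^2=O(t)$. This proves everything except \eqref{eq-critical-value}. That
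formula follows from
$$
3x_i-x_i^3=2\sigma_i+O(\delta^{1.2}),\qquad
A(x)=A(\sigma)+O(\delta^{1.2}),
$$
and the identity $3z_\theta\mu_\theta-z_\theta^3=2z_\theta^3$, valid at the
critical point when $G=0$.
\end{proof}

For $e=(e_\theta)\in[-\eta,\eta]^\Theta$, let $P^e$ be the form obtained from
\eqref{eq-P} by replacing $\eta$ by $e_\theta$ in the term indexed by
$\theta$.

\begin{lemma}
\label{lem-values}
Let $p$ be a critical point of $3\ell-P^e$, let $\sigma$ be its sign vector,
and let $\theta$ be the idle index of $\sigma$.
\begin{enumerate}
\item If $e_{\theta'}=\eta$ for all $\theta'\neq\theta$, then the critical
value differs from $2h(\w)$ by less than $\delta$, where $\w$ is the model
point nearest to $p$.
\item If $e_\theta=-\eta$, then the critical value is not real.
\end{enumerate}
In either case the critical value is nonzero. In particular, $F_A$ is smooth.
\end{lemma}

\begin{proof}
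By lemma~\ref{lem-location} we have
$$
z_\theta^2=e_\theta+O(\delta^{0.9}),\qquad
z_{\theta'}=\pm\bigl(L_{\theta'}(\sigma)^2+e_{\theta'}\bigr)^{1/2}
+O(\delta^{0.6})\quad\text{for }\theta'\neq\theta .
$$
We substitute these into \eqref{eq-critical-value}. In case (1) the idle
term is $O(\delta^{1.05})$. By \eqref{eq-dirichlet}, the other seven terms
differ from the corresponding terms of $2h(\w)$ by at most
$14\delta/50+O(\delta^{1.2})$ in all. In case (2) those seven terms are real
up to $O(\delta^{1.2})$, while the imaginary part of the idle term has
absolute value at least $\kappa\eta^{3/2}\geq\delta^{1.05}$.
\end{proof}

\subsection{Perturbations}
Next we follow the critical points when $P$ is perturbed.

\begin{lemma}
\label{lem-persistence}
Let $G$ be a real cubic form with $\|G\|\leq\delta^{0.94}$. The critical
points of $3\ell-P-G$ are real and nondegenerate. They are indexed by the
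pairs $(\sigma,\tau)$ and depend smoothly on $G$. The corresponding critical
values $v_{\sigma,\tau}(G)$ satisfy
\begin{gather}
\label{eq-v0}
|v_{\sigma,\tau}(0)-2h(\w)|<\delta,\\
\label{eq-vG}
v_{\sigma,\tau}(G)=v_{\sigma,\tau}(0)-G(\w)+O(\delta^{0.1}\|G\|),
\end{gather}
where $\w=\w(\sigma,\tau)$.
\end{lemma}

\begin{proof}
Let $D$ be the closed polydisc centered at $\w$, with radius $\delta^{0.5}$
in each $x_i$ and $\delta^{0.1}$ in each $z_\theta$. Write $\rho_\theta$ for
the right side of the second equation in \eqref{eq-critical}. On $D$ we have
$$
\rho_\theta=L_\theta(\sigma)^2+\eta+O(\delta^{0.34}).
$$
The error is much smaller than $\eta$, so we may use principal square roots
to define
$$
\Phi=\bigl(\sigma_i\sqrt{1+E_i},\ \tau_\theta\sqrt{\rho_\theta}\,\bigr).
$$
This maps $D$ into itself. The $x$-components of $\Phi$ have derivatives
$O(\delta^{0.6})$. Its $z$-components have $x$-derivatives $O(1)$ and
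$z$-derivatives $O(\delta^{0.19})$. For the idle index this uses
$|\rho_\theta|\geq\eta/2$ and $L_\theta(x)=O(\delta^{0.5})$. So $\Phi$ is a
contraction for the norm $\max(|x|,\delta^{0.3}|z|)$.

Its unique fixed point $p(G)$ is real, because $\Phi$ commutes with
conjugation. Near $p(G)$, the equations \eqref{eq-critical} differ from the
equations $p-\Phi(p)=0$ by nonvanishing factors. So $p(G)$ is a nondegenerate
critical point, and depends smoothly on $G$. By lemma~\ref{lem-location},
every critical point arises in this way.

Now \eqref{eq-v0} is lemma~\ref{lem-values}(1). For \eqref{eq-vG}, we
integrate the identity $\frac{d}{dt}v_{\sigma,\tau}(tG)=-G(p(tG))$ and use
$p(tG)\in D$.
\end{proof}

\section{The isotopy to the Fermat cubic}
\label{sec-isotopy}

The Euclidean metric of $\R^{n+3}$ gives a Fubini--Study form on $P(H_\C)$.
Let $\partial_z=\sum_\theta\partial/\partial z_\theta$, a vector in $H$. We
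identify $H$ with $\R^{n+2}$ by orthonormal coordinates $w_0,\dots,w_{n+1}$
in which $\partial_z$ is a positive multiple of $(1,\dots,1)$.

We regard a section of $\mathcal{O}(3)$ as a function $s$ on $H_\C-\{0\}$
with $s(tp)=t^3s(p)$ for $t\in\C^*$. We call $s$ {\it nearly holomorphic} if
it commutes with conjugation and satisfies $|\bar\partial s|<|\partial s|$ at
each of its zeros. The equation of a smooth real cubic is an example. The
goal of this section is the following result.

\begin{theorem}
\label{thm-isotopy}
Every cubic form in the deformation class of $F_A$ is joined to the Fermat
form by a smooth path of nearly holomorphic sections. Consequently it is
symplectically standard.
\end{theorem}

The second sentence follows from the first by an equivariant form of a
well-known argument; compare \cite{auroux}.

\begin{lemma}
\label{lem-hamiltonian}
If $s_t$ is a smooth path of nearly holomorphic sections, with zero sets
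$Z_t\subset\cp^{n+1}$, then there is a Hamiltonian isotopy that commutes with
$\conj$ and carries $Z_0$ to $Z_t$.
\end{lemma}

\begin{proof}
A real-linear map from a Hermitian space to $\C$ whose antilinear part has
smaller norm than its linear part is surjective, with symplectic kernel
\cite[Proposition~3]{donaldson}. So the $Z_t$ form a smooth family of
symplectic submanifolds. We represent the velocity of $Z_t$ by a vector
field along $Z_t$ that is symplectically orthogonal to $Z_t$. Its
contraction with the symplectic form annihilates $TZ_t$. It is therefore the
differential along $Z_t$ of a function $\phi_t$ vanishing on $Z_t$, which we
may choose smoothly in $t$. Since $\conj$ is antisymplectic, the function
$\frac12(\phi_t-\phi_t\circ\conj)$ has the same property. Its Hamiltonian
flow is the required isotopy.
\end{proof}

We construct the path in two steps. Let $P^-$ be the form $P^e$ with all
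$e_\theta=-\eta$. By lemma~\ref{lem-values}(2), $P^-|_H$ is smooth.

\begin{lemma}
\label{lem-cancel}
There is a smooth path of nearly holomorphic sections from $F_A$ to $P^-|_H$.
\end{lemma}

\begin{proof}
Write $x_S=(x_1,\dots,x_4)$. Choose conjugation-invariant smooth functions
$\chi_\theta:\cp^3\to[0,1]$ with disjoint supports, such that $\chi_\theta=1$
on an open neighborhood $N_\theta$ of $[\theta]$. These choices do not depend
on $n$. We define functions $e_\theta(t)$ on $\cp^3$ by linear interpolation
between
$$
e_\theta(0)=\eta,\qquad e_\theta(1)=\eta-2\eta\chi_\theta,\qquad
e_\theta(2)=-\eta .
$$
On $N_\theta$ the vector $e(t)$ is constant. It satisfies hypothesis (1) of
lemma~\ref{lem-values} for $t\leq1$ and hypothesis (2) for $t\geq1$.

For $p\in H_\C-\{0\}$, let $s_t(p)=P^e(p)$, where $e$ is the value of $e(t)$
at $[x_S]$. When $x_S=0$ the choice of $e$ is irrelevant. The functions
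$e_\theta(t)x_1^2$ are homogeneous of degree $2$ in $x_S$, so they are $C^1$,
with zero differential at $x_S=0$. Thus $s_t$ is a $C^1$ section that
commutes with conjugation. We check that it is nearly holomorphic at a
zero $p$.

By lemma~\ref{lem-location}, every singular point of a cubic $P^e|_H$ has
$x_S\neq0$ and $[x_S]\in N_\theta$, where $\theta$ is its idle index. If $p$
has $x_S=0$, or has $[x_S]$ in some $N_\theta$, then $ds_t=dP^e$ at $p$. This
is complex linear. It is nonzero on $H_\C$ by the preceding observation and
lemma~\ref{lem-values}.

Now suppose that $[x_S]$ lies in no $N_\theta$. Then $ds_t=dP^e+\beta$, where
$|\beta|\leq C_1\kappa\eta|z||x_S|$ for an absolute constant $C_1$. Since
$\eta$ is small, it suffices to show that $dP^e|_{H_\C}$ is nonzero and has
norm at least $\kappa|z||x_S|$.

If $|z|\geq15|x_S|$, choose $\theta$ with $|z_\theta|^2\geq|z|^2/8$. We have
$|L_\theta^2+e_\theta x_1^2|\leq13|x_S|^2\leq|z|^2/16$. Hence
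$|\partial P^e/\partial z_\theta|\geq3\kappa|z|^2/16$, which is enough.

If $|z|<15|x_S|$, we use the fact that the points $[\theta]$ are the only
common zeros of the forms $x_i^2-x_1^2$, $i=2,3,4$. By compactness, one of
these forms satisfies $|x_i^2-x_1^2|\geq c_1|x_S|^2$, for an absolute constant
$c_1>0$. The vector $\partial/\partial x_i-\partial/\partial x_1$ lies in $H$,
and the derivative of $P^e$ along it is
$3(x_i^2-x_1^2)+O(\kappa|x_S|^2)$. Again this is enough.

Finally, the condition $|\bar\partial s|<|\partial s|$ along the zero set is
open in the $C^1$ topology. So we may replace $s_t$ by a smooth equivariant
approximation with the same endpoints.
\end{proof}

\begin{lemma}
\label{lem-to-fermat}
There is a path of smooth real cubics from $P^-|_H$ to the Fermat cubic.
\end{lemma}

\begin{proof}
A real cubic with a non-real singular point has at least two singular
points, and such cubics have codimension at least two. So it suffices to
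find a path of cubics without real singular points.

For $0\leq t\leq13$, let $Q_t$ be the form of lemma~\ref{lem-location} with
$G=0$ and
$$
\mu_\theta=L_\theta^2-\eta x_1^2-t\sum x_i^2 .
$$
Thus $Q_0=P^-$. A real singular point of $Q_t|_H$ would give a critical point
of $3\ell-Q_t$ that is either real or purely imaginary. The second
possibility is excluded by $x_i=\sigma_i+O(\delta^{0.6})$. The first is
excluded because, for the idle index $\theta$, we would have
$$
z_\theta^2=\mu_\theta(x)\leq O(\delta^{1.2})-\eta x_1^2<0 .
$$

At $t=13$ every $\mu_\theta$ is negative definite in $x$. Therefore
$\partial_zQ_{13}=3\kappa\sum(z_\theta^2-\mu_\theta)$ is a positive definite
quadratic form. The cubic forms $F$ on $H$ with $\partial_zF$ positive
definite have no real singular points. They form a convex set, which
contains the Fermat form.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-isotopy}]
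Lemmas~\ref{lem-cancel} and~\ref{lem-to-fermat} give the path for $F_A$. Any
form in its deformation class is joined, through smooth real cubics, to
$F_A$ or to its image under the exchange of $w_0$ and $w_1$. This exchange
preserves the metric and the Fermat form. Now apply
lemma~\ref{lem-hamiltonian}.
\end{proof}

\section{Cubic polynomials on the model points}
\label{sec-model}

This section is independent of the geometry. We show that a polynomial which
is bounded above on the model points of height $\delta$, and below on those
of height $-\delta$, is nearly divisible by $\ell$.

\begin{theorem}
\label{thm-division}
Let $u(x,z)$ be a real multilinear polynomial of degree at most $3$, and let
$\beta\geq0$. Suppose that $u(\w)\leq\beta$ whenever $h(\w)=\delta$, and that
$u(\w)\geq-\beta$ whenever $h(\w)=-\delta$. Then
\begin{equation}
\label{eq-division}
u=\ell q+r+\sum(x_i^2-1)a_i,
\end{equation}
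where $q$, $r$ and the $a_i$ have degrees at most $2$, $3$ and $1$, and
$$
q=O(\|u\|),\qquad a_i=O(\|u\|),\qquad r=O(\beta+\delta^{0.6}\|u\|).
$$
\end{theorem}

We need two lemmas. The first explains our choice of the $L_\theta$. Let
$Z\subset\R^{12}$ be the finite set of values taken by
$(x_1,\dots,x_4,z)$ at model points. It does not depend on $n$.

\begin{lemma}
\label{lem-unisolvent}
A multilinear polynomial of degree at most $3$ in $x_1,\dots,x_4,z$ that
vanishes on $Z$ is zero. Hence the norm of any multilinear polynomial of
degree at most $3$ in these variables is bounded by an absolute constant
times its maximum absolute value on $Z$.
\end{lemma}

\begin{proof}
Write the polynomial as
$\sum_J\phi_J(x_1,\dots,x_4)\prod_{\theta\in J}z_\theta$. By varying the signs
$\tau$, we see that $\phi_J(\sigma)\prod_{\theta\in J}L_\theta(\sigma)=0$ for
all $\sigma\in\{\pm1\}^4$. So $\phi_J$ is nonzero at no more than $2|J|$
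points of this cube. But a nonzero multilinear polynomial of degree at most
$d$ in $m\geq d$ variables is nonzero at $2^{m-d}$ or more points of
$\{\pm1\}^m$. (Choose a monomial of top degree. For each assignment of the
other variables, what remains is a nonzero multilinear polynomial.) Since
$\phi_J$ has degree at most $3-|J|$ and $2^{|J|+1}>2|J|$, we get $\phi_J=0$.
\end{proof}

The second lemma is a classical property of Schoenberg's cubic spline
\cite{schoenberg}. It will let us compare inequalities that hold on different
cosets of a lattice. Let $B\geq0$ be the fourfold convolution of the
indicator function of $[-\frac12,\frac12]$. It is supported on $[-2,2]$.

\begin{lemma}
\label{lem-spline}
For all $\alpha,b\in\R$ and every polynomial $\phi$ of degree at most $3$,
$$
\sum_{\xi\in\Z+\alpha}B(\xi-b)\,\phi(\xi)=\phi(b)+\tfrac16\phi''(b).
$$
\end{lemma}

\begin{proof}
The Fourier transform of $B$ vanishes to order $4$ at the nonzero integers.
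By Poisson summation, the sum equals $\int B(\xi-b)\phi(\xi)\,d\xi$. Now use
that $B$ is an even probability density of variance $\frac13$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-division}]
We first reduce to a symmetric case. For $a=1,\dots,4$, let $S_a$ be the
operator that averages a polynomial over all permutations of the variables
within each pool of the $a$th register. These operators commute and do not
increase norms. They preserve the hypothesis, because the permutations
preserve $h$. A monomial of degree at most $3$ involves at most three
registers, so
$$
(1-S_1)(1-S_2)(1-S_3)(1-S_4)u=0 .
$$
Thus $u$ is a signed sum of $15$ polynomials, each satisfying the hypothesis
and each fixed by some $S_a$. It suffices to treat these separately, so we
assume that $S_1u=u$.

Next we divide by $\ell$. Write $2m_0,\dots,2m_k$ for the sums of the
variables in the pools of the first register. Write $y$ for all the
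variables outside that register, including $z$, and $\ell'(y)$ for their
contribution to $\ell$. Modulo the $x_i^2-1$, the elementary symmetric
function of degree $d\leq3$ of a pool is a polynomial of degree $d$ in the
sum of the pool, of norm $O(1)$. So $u$ is congruent to a polynomial of degree
at most $3$ in $y,m_0,\dots,m_k$, of norm $O(\|u\|)$. Set
$\xi_j=\sum_{i\geq j}2^{j-1-i}m_i$ for $1\leq j\leq k$, and $\xi_{k+1}=0$. Then
\begin{equation}
\label{eq-digits}
m_j=2\xi_j-\xi_{j+1}\quad(j\geq1),\qquad
m_0=\tfrac12(\ell-\ell')-\xi_1-\sum_{j\geq1}m_j .
\end{equation}
We substitute these expressions, collect the terms divisible by $\ell$, and
reduce the rest modulo the $x_i^2-1$. This gives \eqref{eq-division}, with
$r=r(y,\xi)$ multilinear in $y$ and with $q,r,a_i$ all $O(\|u\|)$. What remains
is to improve the bound on $r$.

Consider the variables $x_i$ that are neither selectors nor in the first
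register. Since the weights are at most $\frac32$, we can fix a sign vector
$\sigma^0$ for these variables whose weighted sum has absolute value at most
$\frac32$. Let $Y$ be the set of $y$ for which $(x_1,\dots,x_4,z)\in Z$ and
the other coordinates form a sign vector differing from $\sigma^0$ in at
most three places. For $y\in Y$, the number $\ell'(y)$ is an odd multiple of
$\delta$, of absolute value less than $15$.

Fix $y\in Y$ and a sign $\pm$. Since $h-\ell$ depends only on $y$, a model
point extending $y$ has height $\pm\delta$ just when $\ell$ takes a certain
value $t$ there. This $t$ is an odd multiple of $\delta$, and
$t=O(\delta^{0.6})$. Thus $T=\frac12(t-\ell'(y))$ lies in $\delta\Z$, and
$|T|\leq8$. Take any $\xi$ with
\begin{equation}
\label{eq-coset}
\xi_j\in\Z+2^{j-1}T,\qquad|\xi_j|\leq3\qquad(1\leq j\leq k).
\end{equation}
With $\ell=t$, the formulas \eqref{eq-digits} give integers $m_j$; for $j=k$
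this uses $2^kT\in\Z$. They satisfy $|m_j|\leq9$ for $j\geq1$ and
$|m_0|\leq11+9k\leq10k$. So they are realized by a choice of signs in the
pools. This yields a model point $\w$ of height $\pm\delta$ with
$r(y,\xi)=u(\w)-tq(\w)$. Therefore, for all $\xi$ as in \eqref{eq-coset},
\begin{equation}
\label{eq-one-sided}
\pm r(y,\xi)\leq\beta',\qquad\text{where }
\beta'=\beta+O(\delta^{0.6}\|u\|).
\end{equation}

Now let $b\in[-1,1]^k$, and average \eqref{eq-one-sided} with the weights
$\prod_jB(\xi_j-b_j)$. These vanish unless all $|\xi_j|\leq3$. By
lemma~\ref{lem-spline} they sum to $1$, and the average of $r$ is
$r^\sharp(y,b)$. Here $r^\sharp=r+\frac16\Delta r$, and $\Delta$ is the
Laplacian in $\xi$. The point is that $r^\sharp$ does not depend on $T$.
Using both signs, we conclude that
$$
|r^\sharp|\leq\beta'\quad\text{on }Y\times[-1,1]^k .
$$

It follows that $r^\sharp=O(\beta')$, by interpolation in three steps. Each
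monomial in $\xi$ involves at most three variables, so its coefficient is
$O(\beta')$ at every point of $Y$. When this coefficient is expanded in the
variables $x_i-\sigma_i^0$, the new coefficients are finite differences of
order at most three, so they are $O(\beta')$ at every point of $Z$. Then
lemma~\ref{lem-unisolvent} bounds their norms. Finally,
$r=r^\sharp-\frac16\Delta r^\sharp$ because $r$ has degree at most $3$, and
the $\xi_j$ are linear forms in $x$ of norm $O(1)$. So $r=O(\beta')$ as a
polynomial in $x$ and $z$.
\end{proof}

\section{The deformation class of $F_A$}
\label{sec-class}

Set $\e=\delta^{0.97}$. In this section we prove that the whole deformation
class of $F_A$ is exponentially small.

\begin{theorem}
\label{thm-trapped}
Every cubic form in the deformation class of $F_A$ is $\GL(H)$-equivalent to
$(P_A+G)|_H$ for some real cubic form $G$ with $\|G\|\leq\e$.
\end{theorem}

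Call a real cubic form $G$ {\it admissible} if $\|G\|\leq\delta^{0.94}$ and
each $v_{\sigma,\tau}(G)$ is nonzero and has the same sign as
$v_{\sigma,\tau}(0)$. Let $\U$ be the set of forms on $H$ that are
$\GL(H)$-equivalent to $(P+G)|_H$ for some admissible $G$ with
$\|G\|\leq\e$. These forms are smooth, by lemma~\ref{lem-lagrange}, and
$F_A\in\U$. We will show that $\U$ is open and closed in the space of smooth
real cubic forms.

\subsection{Openness}
The main step is that the bound $\|G\|\leq\e$ improves itself.

\begin{lemma}
\label{lem-improve}
If $G$ is admissible and $\|G\|\leq\e$, then there is an admissible
$G'=O(\delta)$ such that $(P+G')|_H$ and $(P+G)|_H$ are $\GL(H)$-equivalent.
\end{lemma}

\begin{proof}
Suppose $\w=\w(\sigma,\tau)$ has height $\delta$. Then
$0<v_{\sigma,\tau}(0)<3\delta$ by \eqref{eq-v0}, and hence
$v_{\sigma,\tau}(G)>0$. Now \eqref{eq-vG} gives $G(\w)\leq4\delta$. In the same
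way, $G(\w)\geq-4\delta$ if $\w$ has height $-\delta$.

Reducing $G$ modulo the $z_\theta^2-L_\theta^2$, and then modulo the $x_i^2-1$,
gives a multilinear polynomial $u=O(\e)$ that agrees with $G$ at the model
points. We apply theorem~\ref{thm-division} to $u$, with $\beta=4\delta$. The
result is
$$
G=\sum(x_i^2-1)a_i+\sum(z_\theta^2-L_\theta^2)b_\theta+\ell q+r,
$$
where $a_i$ and $b_\theta$ have degree at most $1$, the polynomials
$a_i,b_\theta,q$ are $O(\e)$, and $r=O(\delta)$. Replace $a_i$ and $b_\theta$
by their linear parts, and write $q_d,r_d$ for the parts of $q,r$ of degree
$d$. Comparing terms of degrees $3$ and $1$ gives
$$
G=\sum a_ix_i^2+\sum b_\theta(z_\theta^2-L_\theta^2)+\ell q_2+r_3,
\qquad\sum a_i=q_0\ell+r_1 .
$$
By subtracting $r_1$ from $a_1$ and adding $r_1x_1^2$ to $r_3$, we may assume
that $\sum a_i=q_0\ell$.

Let $V$ be the endomorphism of $\R^{n+3}$ with
$$
x_i\circ V=\frac{a_i}{3c_i},\qquad z_\theta\circ V=\frac{b_\theta}{3\kappa}.
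$$
Then $\ell\circ V=\frac13q_0\ell$, so $V$ preserves $H$. The derivative of $P$
along the linear vector field $V$ is
$$
D_VP=\sum a_ix_i^2+\sum b_\theta(z_\theta^2-L_\theta^2)
+O(\e\delta^{0.6})+O(\e\eta).
$$
Therefore $G=D_VP+\ell q_2+O(\delta)$. For $0\leq t\leq1$ we define
$$
G_t=(P+G)\circ(1-tV)-t\ell q_2-P .
$$
The $x$-components of $V$ are $O(\e)$, its $z$-components are $O(\e/\kappa)$,
and the terms of $P$ that involve $z$ are $O(\kappa)$. It follows that
$$
G_t=G-t(D_VP+\ell q_2)+O(\e^2/\kappa)=(1-t)G+O(\delta).
$$
In particular $\|G_t\|\leq\delta^{0.94}$. Since $V=O(\delta^{0.37})$, the map
$1-tV$ is invertible. So $(P+G_t)|_H$ is $\GL(H)$-equivalent to $(P+G)|_H$,
and hence smooth. By lemma~\ref{lem-lagrange}, no $v_{\sigma,\tau}(G_t)$
vanishes. By continuity every $G_t$ is admissible, and we take $G'=G_1$.
\end{proof}

So every element of $\U$ is represented by an admissible $G$ with
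$\|G\|<\e$. These $G$ form an open set, and restriction of forms to $H$ is an
open map. Therefore $\U$ is open.

\subsection{Closedness}
Here we use that nodal cubics are stable in the sense of geometric invariant
theory. This is known \cite{konovalov,park}, but we include a short proof of
the statement we need.

\begin{lemma}
\label{lem-stable}
Let $F$ be a cubic form in $m\geq4$ variables defining a hypersurface with at
worst nodes. Give the variables real weights $r_1,\dots,r_m$, not all zero. If
every monomial of $F$ has nonnegative weight, then $\sum r_i>0$.
\end{lemma}

\begin{proof}
We may assume $r_1\leq\dots\leq r_m$. Let $W_j\subset\C^m$ be the span of the
first $j$ basis vectors.

Suppose that some $W_j$ with $r_j<0$ contains a singular point $p$, and take
$j$ minimal, so that $p_j\neq0$. The kernel of the Hessian at $p$ is spanned
by $p$, so the principal minor omitting $j$ is nonzero. Hence there is a
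permutation $\pi$ of the indices other than $j$ with
$\partial_a\partial_{\pi(a)}F(p)\neq0$ for all $a\neq j$. This forces
$r_a+r_{\pi(a)}+r_j\geq0$. Summing over $a$ gives
$\sum r_i\geq-\frac12(m-3)r_j>0$.

Otherwise, for each $j$ with $r_j<0$, the partial derivatives of $F$ have no
common zero in $P(W_j)$. So at least $j$ of them are not identically zero on
$W_j$. If $\partial_aF$ is one of these then $r_a+2r_j\geq0$. Hence
$r_{m+1-j}\geq-2r_j$ whenever $r_j<0$, and again $\sum r_i>0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-trapped}]
Suppose that $F_j\circ g_j$ converges to a smooth form $F'$, where
$g_j\in\GL(H)$ and $F_j=(P+G_j)|_H$, with $G_j$ admissible and
$\|G_j\|\leq\e$. After passing to a subsequence, $G_j$ converges to some $G$.
The limit $F=(P+G)|_H$ has at worst nodes, by lemmas~\ref{lem-lagrange}
and~\ref{lem-persistence}.

Write $g_j=k_jd_jk_j'$, with $k_j,k_j'$ orthogonal and $d_j$ diagonal with
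positive entries. Let $r_j\in\R^{n+2}$ be the vector of logarithms of these
entries. We may assume that $k_j\to k_\infty$ and $k_j'\to k_\infty'$. Then
$$
F_j\circ k_j\to F\circ k_\infty,\qquad
F_j\circ k_j\circ d_j\to F'\circ(k_\infty')^{-1}.
$$
If the $r_j$ were unbounded, we could assume that $|r_j|\to\infty$ and
$r_j/|r_j|\to r\neq0$. With respect to the weights $r$, every monomial of
$F\circ k_\infty$ would have weight $\leq0$, and every monomial of
$F'\circ(k_\infty')^{-1}$ would have weight $\geq0$. By
lemma~\ref{lem-stable}, the sum of the entries of $r$ would be both negative
and positive.

So a subsequence of the $g_j$ converges to some $g\in\GL(H)$, and
$F'=F\circ g$. Then $F$ is smooth, so no $v_{\sigma,\tau}(G)$ vanishes, and
$G$ is admissible by continuity. Thus $F'\in\U$.

We have shown that $\U$ is open and closed among the smooth real cubic
forms. Being $\GL(H)$-invariant, it contains the deformation class of $F_A$.
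\end{proof}

\section{The number of components}
\label{sec-count}

It remains to show that few of the $F_A$ can lie in the same deformation
class. We use a theorem of Warren \cite[Theorem~3]{warren}. It implies that
$s\geq m$ real polynomials of degree at most $d$ in $m$ variables realize at
most $(11ds/m)^m$ sign patterns at the points where none of them vanishes.

\begin{lemma}
\label{lem-few}
A deformation class contains $F_A$ for at most $2^{2n^3}$ values of
$A\in\A$.
\end{lemma}

\begin{proof}
Take all the variables except $x_1$ as coordinates on $H$. For a cubic form
$F$ on $H$, let $\alpha(F)$ be the part of $F$ that is multilinear in the free
variables and involves no others. Then $\alpha(F_A)=\alpha(F_0)+A$.

Fix a form $F$ in the class. If $F_A$ lies in the class, then
theorem~\ref{thm-trapped} provides $g\in\GL(H)$ with
$$
\alpha(F\circ g)-\alpha(F_0)=A+O(\e).
$$
The error is less than $\delta'/4$. So no coefficient of the left side lies
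in $\delta'(\Z+\frac12)$, and $A$ is determined by comparing each coefficient
with each element of $\delta'(\Z+\frac12)\cap[-1,1]$. These comparisons are
the signs of at most $2^n$ polynomials of degree at most $3$ in the $(n+2)^2$
entries of $g$, and the polynomials do not depend on $A$. By Warren's theorem
there are at most $(33\cdot2^n)^{(n+2)^2}\leq2^{2n^3}$ possibilities for $A$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-main}]
By \eqref{eq-size-of-A} and lemma~\ref{lem-few}, the $F_A$ lie in at least
$2^{c_0n^4-2n^3}$ different deformation classes. By
theorem~\ref{thm-isotopy}, these classes consist of symplectically standard
cubics.

For the upper bound, recall that the discriminant $\mathrm{Disc}$ is a
polynomial of degree $(n+2)2^{n+1}$ in $\binom{n+4}{3}$ variables. The space
of smooth real cubic forms is homeomorphic to the real hypersurface
$y\cdot\mathrm{Disc}=1$. By \cite{milnor}, a real hypersurface of degree $d$ in
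$\R^m$ has at most $d(2d-1)^{m-1}$ components. In our case this is at most
$2^{Cn^4}$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor-covers}]
Let $s_t$ be a path as in theorem~\ref{thm-isotopy}. Each $s_t$ is transverse
to the zero section. So the equations $y^3=s_t$ define a smooth family of
compact submanifolds of the total space of $\mathcal{O}(1)$. The finite group
generated by conjugation and by $y\mapsto e^{2\pi i/3}y$ acts on this family,
preserving each fiber. An invariant connection trivializes the family
equivariantly.
\end{proof}

\begin{remarks}
(1) Theorem~\ref{thm-trapped} and lemma~\ref{lem-persistence} show why the
pairs of critical points cannot be cancelled algebraically. Every cubic in
the class of $F_A$ has a presentation in which all $2^{n+3}$ critical points
are still real. The path of lemma~\ref{lem-cancel} lowers $\eta$ only where
the corresponding index is idle, and no path of cubic forms can do that.

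(2) All the estimates are effective, but we have not computed the dimension
from which theorem~\ref{thm-main} holds. The smallest dimension in which real
cubics fail to be quasi-simple is at least five, by \cite{krasnov,FK}, and we
do not know its value.
\end{remarks}

\end{document}
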